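\documentclass[12pt]{article}

\usepackage{amsmath, amsfonts, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bZ}{{\mathbf Z}}
\newcommand{\bQ}{{\mathbf Q}}
\newcommand{\bR}{{\mathbf R}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\De}{\Delta}

\begin{document}
\begin{center}
{\Large \bf A Bruck--Ryser theorem for tight equiangular frames\\[0.5ex] and strongly regular graphs}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
{\bf Abstract.} We use the lattice generated by a tight frame to obtain a new necessary condition for the
existence of the frame. If there is a real tight equiangular $(k,n)$ frame with cosine $1/\al$ and if
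$\al n/(2k)$ is a sum of two coprime squares, then $k \equiv \al \pmod 4$. A similar congruence holds for every
strongly regular graph whose two nontrivial eigenvalues differ by a sum of two coprime squares. It excludes
several infinite families and fifteen parameter sets on at most $352$ vertices that are open in the standard
tables, among them $(96,35,10,14)$ and the triangle-free sets $(176,25,0,4)$ and $(352,26,0,2)$. It also gives
a short proof of the computer-assisted theorem that there is no $(19,76)$ frame. Finally, it excludes infinitely
many orders of generalized quadrangles that satisfy the classical conditions, for instance $(10,15)$.
\end{quote}

\section{Introduction}

Take integers $2 \le k < n$ and unit vectors $f_1, \ldots, f_n$ in $\bR^k$, and write them as the columns of a
matrix $G$. We speak of a unit tight equiangular $(k,n)$ frame if $GG'=(n/k)I$ and $|(f_i,f_j)|$ has the same
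value $1/\al$ for all $i \neq j$. Here the prime denotes the transpose, and necessarily
$\al=\sqrt{k(n-1)/(n-k)}$. B\"ottcher, Fukshansky, Garcia, Maharaj, and Needell~\cite{BFGMN} studied the group
$\La(G)=G\bZ^n$. It is a lattice exactly if $\al$ is rational~\cite{BFGMN, BF}, and they computed its determinant
and its minimal vectors for a number of known frames. We ask the question in the opposite direction.

\medskip
{\em For which $(k,n)$ does the arithmetic of $\La(G)$ prevent the frame $G$ from existing?}

\medskip
Deciding which pairs $(k,n)$ occur is the central problem about these frames; see~\cite{FM, Sus}. Few general
necessary conditions are known. Let $n>k+1$ and put $\be=(n-1)/\al$. If $n \neq 2k$, then $\al$ and $\be$ are odd
integers. If $n=2k$, then $k$ is odd and $n-1$ is a sum of two squares. In either case one has Gerzon's inequalities
\begin{equation}
n \le k(k+1)/2, \qquad n \le (n-k)(n-k+1)/2. \label{Ger}
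\end{equation}
The condition on two squares is a relative of the Bruck--Ryser theorem on projective planes~\cite{BR}. It is
empty when $\al$ is rational, that is, when $\La(G)$ is a lattice. Some further pairs have been excluded
individually. The smallest is $(19,76)$, which Azarija and Marc~\cite{AM} ruled out by an extensive computer search.

\medskip
Tight equiangular frames correspond to a special class of strongly regular graphs~\cite{Wal}, and the situation
for these graphs is similar. The general tests are the integrality of the multiplicities, a number of inequalities,
and special conditions for conference graphs and for $\mu=1$. Many small parameter sets pass all tests and have
remained undecided; see the tables in~\cite[Chapter~12]{BVM}.

\medskip
Lattices have been used in nonexistence proofs before. The closest earlier work is that of Bannai, Munemasa, and
Venkov~\cite{BMV} and of Nebe and Venkov~\cite{NV}, recently continued by Xu~\cite{Xu}. It concerns frames with
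$n=k(k+1)/2$. In~\cite{BMV, NV} the fourth moments of such a frame are used to restrict the discriminant group of its
lattice, which is then compared with the dimension. We take over the idea of such a comparison. Even lattices were
attached to equiangular lines by Deza and Grishukhin~\cite{DG}, and lattice methods have lately been applied to
equiangular lines in dimensions $18$ to $20$ in~\cite{DLY, E19} and to the graph parameters $(266,45,0,9)$
in~\cite{Aki}. Haemers~\cite{Hae} used rational quadratic forms to exclude certain incidence structures on a given graph.

\medskip
For a general frame only the second moments are available, and the parameters do not determine the discriminant
group. This is the familiar fact that graphs with equal parameters may have different $p$-ranks~\cite{BvE}. We
show that the odd part of the order of this group can nevertheless often be computed modulo $4$ in two independent ways.
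Equating the results gives our condition.

\section{Main results}

A positive integer $m$ is a sum of two coprime squares if and only if it is divisible neither by $4$ nor by a prime
congruent to $3$ modulo $4$. The first such numbers are
\[1,\ 2,\ 5,\ 10,\ 13,\ 17,\ 25,\ 26,\ 29,\ 34,\ 37,\ 41,\ 50.\]

Let $X$ be a real $k \times n$ matrix with columns $x_1, \ldots, x_n$, and let $m$ be a positive integer. We call $X$
a rational tight frame with bound $m$ if $XX'=mI$ and the Gram matrix $X'X$ has rational entries. We denote by $N(X)$
the order of the subgroup of $(\bQ/\bZ)^n$ generated by the columns of $X'X$. The frame is called balanced if its
vectors have equal lengths and $x_1+\cdots+x_n=0$. In that case, taking traces gives $(x_j,x_j)=mk/n$.

\begin{thm} \label{Theo A}
Let $X$ be a balanced rational tight frame of $n$ vectors in $\bR^k$ whose bound $m$ is a sum of two coprime squares.
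Write $mk/n=a/b$ in lowest terms. If $N(X)$ is odd, then, modulo $4$,
\[N(X) \equiv \left\{\begin{array}{ll} 1-k & \mbox{if $a$ is even},\\[0.5ex]
1+k(ab-1) & \mbox{if $a$ is odd}.\end{array}\right.\]
\end{thm}

In our applications all entries of $X'X$ are congruent to one another modulo $\bZ$. Then $N(X)=b$, and the theorem
becomes a condition on $k,n,m$ alone. For equiangular frames it takes the following form.

\begin{thm} \label{Theo B}
Suppose there is a unit tight equiangular $(k,n)$ frame and $\al n/(2k)$ is a sum of two coprime squares. Then $\al$ is
an odd integer and
\[k \equiv \al \pmod 4.\]
\end{thm}

\begin{cor} \label{Cor B}
{\rm (a)} If $p \equiv 5 \pmod 8$ is a prime and $k=(3p^2+1)/4$, then there is no unit tight equiangular $(k,4k)$ frame.
In particular, there are no $(19,76)$, $(127,508)$, and $(631,2524)$ frames.

\medskip
{\rm (b)} There is a dense set of numbers $\ga$ in $(1,\infty)$ with the following property. For infinitely many pairs
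$(k,n)$ with $n/k=\ga$, the numbers $\al$ and $\be$ are odd integers and~(\ref{Ger}) holds, but no unit tight equiangular
$(k,n)$ frame exists.
\end{cor}

A graph is strongly regular with parameters $(n,\ka,\la,\mu)$ if it has $n$ vertices, each of degree $\ka$, and two
distinct vertices have $\la$ common neighbors if they are adjacent and $\mu$ common neighbors if they are not. We always
assume that the graph is connected and not complete. Its adjacency matrix then has exactly two eigenvalues
$\theta>\tau$ besides $\ka$, and
\begin{equation}
\theta+\tau=\la-\mu, \qquad \theta\tau=\mu-\ka, \qquad (\ka-\theta)(\ka-\tau)=\mu n. \label{eig}
\end{equation}
The multiplicity of $\tau$ is $((n-1)\theta+\ka)/(\theta-\tau)$, and the two multiplicities add up to $n-1$;
see~\cite[Section~1.1]{BVM}.

\begin{thm} \label{Theo C}
Consider a strongly regular graph on $n$ vertices for which $m=\theta-\tau$ is a sum of two coprime squares. Let $k$ be the
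multiplicity of $\theta$ or of $\tau$, and write $mk/n=a/b$ in lowest terms. For at least one of the two choices of $k$ the
number $b$ is odd, and for every such choice the following hold.

\medskip
{\rm (i)} If $a$ is even, then $k$ is even and $b \equiv (-1)^{k/2} \pmod 4$.

\medskip
{\rm (ii)} If $a$ is odd and $k$ is even, then $b \equiv 1 \pmod 4$.

\medskip
{\rm (iii)} If $a$ and $k$ are odd, then $a \equiv 1 \pmod 4$.
\end{thm}

\begin{cor} \label{Cor C}
There is no strongly regular graph with any of the following parameters.

\medskip
{\rm (a)} The parameters in Table~\ref{table1}.

\medskip
{\rm (b)} The negative Latin square parameters $(q^2,\,g(q+1),\,g^2+3g-q,\,g(g+1))$, where $g \ge 1$ is odd and all prime
factors of $q$ are congruent to $1$ modulo $4$.

\medskip
{\rm (c)} The triangle-free parameters $(n,\,q^2+1,\,0,\,2)$, where $q \equiv 5 \pmod 8$ and all prime factors of $q$ are
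congruent to $1$ modulo $4$.
\end{cor}

Four rows of Table~\ref{table1} were settled earlier by other methods. The remaining fifteen are open
in~\cite{BVM} and, to our knowledge, have not been decided since.

\begin{table}[ht]
\caption{Some parameter sets excluded by Theorem~\ref{Theo C}. The exponents are multiplicities.}
\label{table1}
{\small
\[\begin{array}{|l|l|c|c|c|c|l|}
\hline
(n,\ka,\la,\mu) & \theta,\ \tau & m & k & a/b & \mbox{Violates} & \mbox{Earlier proof}\\
\hline
\hline
(75,32,10,16) & 2^{56},\ (-8)^{18} & 10 & 18 & 12/5 & \mbox{(i)} & \mbox{\cite{AM}}\\
(76,30,8,14) & 2^{57},\ (-8)^{18} & 10 & 18 & 45/19 & \mbox{(ii)} & \mbox{\cite{BPR}}\\
(76,35,18,14) & 7^{19},\ (-3)^{56} & 10 & 56 & 140/19 & \mbox{(i)} & \mbox{via \cite{AM}}\\
(96,35,10,14) & 3^{63},\ (-7)^{32} & 10 & 32 & 10/3 & \mbox{(i)} & \\
(105,40,15,15) & 5^{48},\ (-5)^{56} & 10 & 56 & 16/3 & \mbox{(i)} & \\
(112,36,10,12) & 4^{63},\ (-6)^{48} & 10 & 48 & 30/7 & \mbox{(i)} & \\
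(120,34,8,10) & 4^{68},\ (-6)^{51} & 10 & 68 & 17/3 & \mbox{(ii)} & \\
(120,35,10,10) & 5^{56},\ (-5)^{63} & 10 & 56 & 14/3 & \mbox{(i)} & \\
(133,32,6,8) & 4^{76},\ (-6)^{56} & 10 & 56 & 80/19 & \mbox{(i)} & \\
(169,42,5,12) & 3^{126},\ (-10)^{42} & 13 & 42 & 42/13 & \mbox{(i)} & \\
(169,70,27,30) & 5^{98},\ (-8)^{70} & 13 & 70 & 70/13 & \mbox{(i)} & \\
(176,25,0,4) & 3^{120},\ (-7)^{55} & 10 & 120 & 75/11 & \mbox{(ii)} & \\
(209,52,15,12) & 8^{76},\ (-5)^{132} & 13 & 132 & 156/19 & \mbox{(i)} & \\
(235,52,9,12) & 5^{140},\ (-8)^{94} & 13 & 94 & 26/5 & \mbox{(i)} & \\
(289,54,1,12) & 3^{234},\ (-14)^{54} & 17 & 54 & 54/17 & \mbox{(i)} & \mbox{\cite{BoRa}}\\
(289,90,23,30) & 5^{198},\ (-12)^{90} & 17 & 90 & 90/17 & \mbox{(i)} & \\
(289,126,53,56) & 7^{162},\ (-10)^{126} & 17 & 126 & 126/17 & \mbox{(i)} & \\
(300,26,4,2) & 6^{117},\ (-4)^{182} & 10 & 182 & 91/15 & \mbox{(ii)} & \\
(352,26,0,2) & 4^{208},\ (-6)^{143} & 10 & 208 & 65/11 & \mbox{(ii)} & \\
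\hline
\end{array}\]}
\end{table}

\medskip
A generalized quadrangle of order $(s,t)$ is a system of points and lines with $s+1$ points on each line and $t+1$ lines
through each point, such that two points lie on at most one line and a point outside a line is collinear with exactly one
point of that line. For $s,t>1$ the classical restrictions on the order are that $s+t$ divides $st(s+1)(t+1)$, that
$t=s^2$ or $t \le s^2-s$, and that the same holds with $s$ and $t$ exchanged~\cite[Section~1.2]{PT}. We add the following one.

\begin{thm} \label{Theo D}
Let $s$ or $t$ be congruent to $3$ modulo $4$, and let $s+t$ be a sum of two coprime squares. Then there is no generalized
quadrangle of order $(s,t)$. There is not even a strongly regular graph with the parameters of its collinearity graph.
\end{thm}

For example, the orders $(10,15)$, $(15,35)$, $(26,39)$, and $(34,51)$ satisfy the classical restrictions and do not occur.

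\begin{rem} {\rm The hypothesis on $m$ cannot be omitted. The $(5,10)$ and $(6,16)$ frames have $\al=3$, with
$\al n/(2k)=3$ and $4$, respectively, and neither satisfies $k \equiv \al \pmod 4$. The word ``coprime'' is needed too:
there is a strongly regular $(81,30,9,12)$ graph~\cite{BVM}, and it has $m=9$, $k=30$, $a/b=10/3$ and also $k=50$,
$a/b=50/9$, of which the latter contradicts~(i). Our results therefore say nothing about a $(99,14,1,2)$ graph, where $m=7$,
about a Moore graph of degree $57$, where $m=15$, or about frames with $n=k(k+1)/2$ and $k \ge 7$, where $3$ divides
$\al n/(2k)$.}
\end{rem}

\section{The determinant of the lattice of a tight frame}

Let $X$ be a rational tight frame with bound $m$, and put $\La=X\bZ^n$ and $N=N(X)$. The matrix $NX'X$ has integer entries,
so $N(x,x)$ is an integer for all $x \in \La$. Hence $\La$ is discrete, and since $X$ has rank $k$, it is a full rank lattice.
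As in~\cite{BFGMN}, we write $\det\La$ for the volume of a fundamental domain. Thus
\[\De:=(\det \La)^2\]
is the determinant of the Gram matrix of any basis of $\La$. The first proposition tells us which primes may occur in $\De$.

\begin{prop} \label{Prop 1}
We have $\De=M/N$, where $M$ is a positive divisor of $m^k$.
\end{prop}

{\em Proof.} The dual lattice is $\La^*=\{y \in \bR^k: X'y \in \bZ^n\}$. The homomorphism
\[\La \to (\bQ/\bZ)^n, \qquad x \mapsto X'x+\bZ^n,\]
has the kernel $\La \cap \La^*$, and its image is generated by the columns of $X'X$. So $\La\cap\La^*$ has index $N$ in $\La$.
If $y \in \La^*$, then $my=X(X'y) \in \La$. Hence $m\La^* \subset \La \cap \La^*$, and the index $M$ of $\La\cap\La^*$ in
$\La^*$ divides $m^k$. Finally,
\[N\det\La=\det(\La\cap\La^*)=M\det\La^*=M/\det\La. \quad\square\]

\begin{rem} {\rm Let $G$ be a unit tight equiangular $(k,n)$ frame with rational $\al$. Then $\al$ and $\al n/k$ are
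integers (see Section~4), and Proposition~\ref{Prop 1} for $X=\sqrt{\al}\,G$ shows that $\al^k(\det\La(G))^2$ is an integer
dividing $(\al n/k)^k$. This agrees with Table~1 of~\cite{BFGMN} except in the $(25,50)$ row. There only the primes $2$ and $7$
can occur, so the volume given in that row cannot be the determinant of the whole lattice $\La(G)$.}
\end{rem}

Write $\De=2^{\nu}\De_0$, where $\De_0$ is a quotient of two odd positive integers. The second proposition gives $\De_0$
modulo $4$ without reference to its prime factors. We denote by $\bZ_2$ and $\bQ_2$ the $2$-adic integers and numbers, and
congruences are understood in $\bZ_2$. Recall that every unit $u$ of $\bZ_2$ satisfies $u^2 \equiv 1 \pmod 8$, and that
\begin{equation}
u_1\cdots u_r \equiv 1+(u_1-1)+\cdots+(u_r-1) \pmod 4 \label{prod}
\end{equation}
for units $u_1, \ldots, u_r$.

\begin{prop} \label{Prop 2}
Suppose $X$ is balanced, $N$ is odd, and $m$ is not divisible by $4$. Write $mk/n=a/b$ in lowest terms. Then
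$\De_0 \equiv 1-k \pmod 4$ if $a$ is even, and $\De_0 \equiv 1+k(ab-1) \pmod 4$ if $a$ is odd.
\end{prop}

{\em Proof.} The scalar product is rational on $\La$, so it extends to a nondegenerate symmetric bilinear form on
$V=\La\otimes\bQ_2$. Since $N$ is odd, $b$ is odd and the form takes values in $\bZ_2$ on $\La_2=\La\otimes\bZ_2$. As $X$ is
tight and balanced, we have
\begin{equation}
\sum_{j=1}^n (x_j,y)^2=m\,(y,y), \qquad \sum_{j=1}^n (x_j,y)=0. \label{mom}
\end{equation}
In the coordinates of $y$ with respect to a basis of $\La$, these are polynomial identities with rational coefficients. They
therefore hold for all $y \in V$.

\medskip
Suppose $y \in V$ and $(x_j,y) \in \bZ_2$ for all $j$. Because $\xi^2 \equiv \xi \pmod 2$ for $\xi \in \bZ_2$, the two
identities~(\ref{mom}) give $m\,(y,y) \in 2\bZ_2$. As $4$ does not divide $m$, we have proved that
\begin{equation}
(x,y) \in \bZ_2 \ \mbox{ for all } x \in \La_2 \quad\Longrightarrow\quad (y,y) \in \bZ_2. \label{dual}
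\end{equation}

By the Jordan decomposition of $2$-adic forms~\cite[Chapter~15, Theorem~2]{CS}, the module $\La_2$ has a basis whose Gram
matrix is block diagonal with blocks of the two kinds
\[2^e\,(u), \qquad 2^e\left(\begin{array}{cc} 2\xi & u\\ u & 2\eta\end{array}\right),\]
where $e \ge 0$, $\xi,\eta \in \bZ_2$, and $u$ is a unit. If $z$ is the basis vector of a block of the first kind,
then~(\ref{dual}) applies to $y=2^{-e}z$ and yields $2^{-e}u \in \bZ_2$. Hence $e=0$ in all blocks of the first kind.

\medskip
Let $z_1, \ldots, z_h$ be the basis vectors of these blocks, put $u_i=(z_i,z_i)$, and let $\ell$ be the number of blocks of the
second kind. Thus $k=h+2\ell$. Define
\[w=z_1+\cdots+z_h, \qquad T=(w,w)=u_1+\cdots+u_h.\]
A block of the second kind has the determinant $4^e(4\xi\eta-u^2)$, and $4\xi\eta-u^2 \equiv -1 \pmod 4$. A change of basis
multiplies the Gram determinant by the square of a unit. Consequently, by~(\ref{prod}),
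\begin{equation}
\De_0 \equiv (-1)^\ell u_1\cdots u_h \equiv 1-2\ell+(T-h)=1-k+T \pmod 4. \label{DT}
\end{equation}

It remains to find $T$ modulo $4$. Let first $a$ be even. The generators $x_j$ of $\La_2$ satisfy $(x_j,x_j)=a/b \in 2\bZ_2$,
so $(x,x) \in 2\bZ_2$ for all $x \in \La_2$. Hence $h=0$ and $T=0$, and~(\ref{DT}) is the assertion.

\medskip
Now let $a$ be odd. If $x \in \La_2$ has the coefficients $\xi_1, \ldots,\xi_h$ at $z_1, \ldots,z_h$, then
\[(x,x) \equiv \sum_{i=1}^h u_i\xi_i^2 \equiv \sum_{i=1}^h u_i\xi_i=(x,w) \pmod 2.\]
Since $(x_j,x_j)=a/b$ is a unit, all numbers $(x_j,w)$ are units. The first identity in~(\ref{mom}) with $y=w$ now gives
$mT \equiv n \pmod 8$. As $4$ does not divide $m$, it follows that
\[T \equiv \frac{n}{m}=\frac{kb}{a} \equiv kab \pmod 4.\]
Inserting this in~(\ref{DT}) completes the proof. $\;\:\square$

\bigskip
{\em Proof of Theorem~\ref{Theo A}.} All odd primes dividing $m$ are congruent to $1$ modulo $4$. Hence so is the odd part of the
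number $M$ in Proposition~\ref{Prop 1}, and we get $\De_0 \equiv 1/N \equiv N \pmod 4$. Since $4$ does not divide $m$,
Proposition~\ref{Prop 2} applies and gives the theorem. $\;\:\square$

\section{Unit tight equiangular $\boldsymbol{(k,n)}$ frames}

An equiangular frame need not be balanced. We obtain a balanced frame from it by changing signs and projecting along one of
its vectors.

\medskip
{\em Proof of Theorem~\ref{Theo B}.} Put $m=\al n/(2k)$ and write $G'G=I+(1/\al)C$. The matrix $C=(c_{ij})$ has zeros on the
diagonal and $\pm 1$ elsewhere. Its eigenvalues are $-\al$ and $\al(n-k)/k=\be$. They are algebraic integers, so they are
integers as soon as $\al$ is rational, which is the case here. We have $\al+\be=\al n/k=2m$ and $\al\be=n-1$, and
\[C^2=(\be-\al)C+\al\be I.\]
An off-diagonal entry of $C^2$ is a sum of $n-2$ terms $\pm 1$, and $\be-\al$ is even. Hence $n$ is even, and $\al\be=n-1$ shows
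that $\al$ is odd.

\medskip
Replacing some $f_j$ by $-f_j$, we may assume that $(f_j,f_n)=1/\al$ for all $j<n$. The vectors
\[x_j=\sqrt{\frac{\al}{2}}\left(f_j-\frac{1}{\al}f_n\right), \qquad j=1, \ldots,n-1,\]
lie in the orthogonal complement of $f_n$, which we identify with $\bR^{k-1}$. For $y$ in this complement,
\[\sum_{j=1}^{n-1}(x_j,y)^2=\frac{\al}{2}\sum_{j=1}^n(f_j,y)^2=m\,(y,y).\]
Furthermore,
\[\frac{n}{k}f_n=\sum_{j=1}^n (f_j,f_n)f_j=f_n+\frac{1}{\al}\sum_{j=1}^{n-1}f_j,\]
so $f_1+\cdots+f_{n-1}$ is a multiple of $f_n$ and $x_1+\cdots+x_{n-1}=0$. Finally,
\[(x_j,x_j)=\frac{\al^2-1}{2\al}, \qquad (x_i,x_j)=\frac{\al^2-1}{2\al}+\frac{c_{ij}-\al}{2} \quad (i \neq j).\]
Thus the $x_j$ form a balanced rational tight frame $X$ in $\bR^{k-1}$ with bound $m$. Since $\al$ is odd, all entries of $X'X$ are
congruent modulo $\bZ$ to $a/b$ with $a=(\al^2-1)/2$ and $b=\al$. This fraction is in lowest terms, $a$ is even, and $N(X)=\al$.
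Theorem~\ref{Theo A}, with $k-1$ in place of $k$, gives $\al \equiv 2-k \pmod 4$. Hence $k$ is odd, and for odd $k$ we have
$2-k \equiv k \pmod 4$. $\;\:\square$

\bigskip
{\bf There is no (19,76) frame.} Here $\al=5$ and $\al n/(2k)=10=1^2+3^2$, but $19 \not\equiv 5 \pmod 4$. In terms of Section~3,
the $75$ projected vectors would generate a lattice in $\bR^{18}$ for which $\De_0$ is a power of $5$ by Proposition~\ref{Prop 1}
and is congruent to $3$ modulo $4$ by Proposition~\ref{Prop 2}. $\;\:\square$

\bigskip
{\em Proof of Corollary~\ref{Cor B}.} Let $r=5^i$ with $i \ge 0$, and let $u$ be an integer not divisible by $5$ such that
$u \equiv 1 \pmod 4$ and $0<u<4r$. The numbers $\ga=4r/u$ are dense in $(1,\infty)$. By Dirichlet's theorem there are infinitely many
primes $p$ with
\[up \equiv 5 \pmod 8, \qquad up \equiv 1 \pmod r,\]
and each of them is congruent to $1$ modulo $4$. Put
\[\al=up, \qquad \be=(4r-u)p, \qquad n=\al\be+1, \qquad k=\frac{n}{\ga}=\al^2-u\,\frac{\al^2-1}{4r}.\]
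The numbers $\al$ and $\be$ are odd. Since $\al^2-1$ is divisible by $r$ and congruent to $8$ modulo $16$, the number
$(\al^2-1)/(4r)$ is an integer congruent to $2$ modulo $4$. So $k$ is an integer and $k \equiv 3 \pmod 4$. From
$(n-k)/k=\ga-1=\be/\al$ we get $k(n-1)/(n-k)=\al^2$, which means that $\al$ and $\be$ are the numbers associated with the pair
$(k,n)$. Now $\al n/(2k)=2rp$ is a sum of two coprime squares, while $\al \equiv 1 \not\equiv k \pmod 4$. By
Theorem~\ref{Theo B}, there is no $(k,n)$ frame. As $n/k=\ga$ is fixed, the inequalities~(\ref{Ger}) hold for large $p$. This
proves~(b), and~(a) is the case $r=u=1$. $\;\:\square$

\section{Strongly regular graphs}

{\em Proof of Theorem~\ref{Theo C}.} Since $\theta+\tau$ and $\theta-\tau$ are integers, the algebraic integers $\theta$ and $\tau$
are rational and hence integers. Let $A$ be the adjacency matrix and $J$ the all-ones matrix. Let $E_\theta$ and $E_\tau$ be the
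orthogonal projections onto the eigenspaces of $\theta$ and $\tau$. Comparing the two sides on each of the three eigenspaces of $A$,
we see that
\begin{equation}
mE_\theta=A-\tau I-\frac{\ka-\tau}{n}J, \qquad mE_\tau=\theta I-A+\frac{\ka-\theta}{n}J. \label{proj}
\end{equation}
Let $E$ be one of these two projections and let $k$ be its rank. Choose an orthonormal basis of the range of $E$, multiply its vectors
by $\sqrt{m}$, and take them as the rows of a matrix $X$. Then $XX'=mI$ and $X'X=mE$. The rows of $X$ are orthogonal to the all-ones
vector, so the columns add up to zero. By~(\ref{proj}), the matrix $X'X$ is rational, its diagonal is constant, and all its entries are
congruent modulo $\bZ$. Hence $X$ is a balanced rational tight frame with bound $m$, and $N(X)=b$.

\medskip
Let $b$ be odd, so that Theorem~\ref{Theo A} applies. If $a$ is even, we get $b \equiv 1-k \pmod 4$, which is~(i). If $a$ is odd, we get
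$b \equiv 1+k(ab-1) \pmod 4$, where $ab-1$ is even. For even $k$ this says $b \equiv 1 \pmod 4$. For odd $k$ it says
$b \equiv ab \pmod 4$, that is, $a \equiv 1 \pmod 4$. This proves~(ii) and~(iii).

\medskip
It remains to show that $b$ is odd for one of the two projections. By~(\ref{proj}) and~(\ref{eig}), the two values of $b$ are the
denominators of
\[\frac{\ka-\tau}{n}=\frac{\mu}{\ka-\theta} \quad\mbox{and}\quad \frac{\ka-\theta}{n}=\frac{\mu}{\ka-\tau}.\]
We are done if $\ka-\theta$ or $\ka-\tau$ is odd. Otherwise $\ka,\theta,\tau$ have the same parity, and so $\mu=\ka+\theta\tau$ is even.
The even numbers $\ka-\theta$ and $\ka-\tau$ differ by $m$, which is not divisible by $4$. One of them is therefore twice an odd number,
and the corresponding fraction has an odd denominator. $\;\:\square$

\bigskip
{\em Proof of Corollary~\ref{Cor C}.} (a) The eigenvalues and multiplicities in Table~\ref{table1} follow from~(\ref{eig}) and the formula
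after it. In each row $b$ is odd and the indicated condition fails.

\medskip
(b) Here $\theta=g$, $\tau=g-q$, and $m=q$. The multiplicity of $\tau$ is $k=g(q+1)$, which is congruent to $2$ modulo $4$. We have
$mk/n=g(q+1)/q$. So $a$ is even and $b$ divides $q$, whence $b \equiv 1 \pmod 4$. This contradicts~(i).

\medskip
(c) Here $\theta=q-1$, $\tau=-q-1$, $m=2q$, and $n=(q^2-q+2)(q^2+q+2)/2$. Let $k$ be the multiplicity of $\theta$. Reading off the diagonal
in~(\ref{proj}), we obtain
\[\frac{mk}{n}=q+1-\frac{1}{b}, \qquad b=\frac{q^2-q+2}{2}, \qquad a=(q+1)b-1.\]
Since $q \equiv 5 \pmod 8$, we have $b \equiv 3 \pmod 4$, the number $a$ is odd, and $k=a(q^2+q+2)/(2q)$ is even. This
contradicts~(ii). $\;\:\square$

\section{Generalized quadrangles}

The collinearity graph of a generalized quadrangle of order $(s,t)$ is strongly regular with the parameters
\[\big((s+1)(st+1),\ s(t+1),\ s-1,\ t+1\big);\]
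see~\cite[Section~1.2]{PT}. Every graph with these parameters has $\theta=s-1$ and $\tau=-t-1$, so that $m=s+t$.

\medskip
{\em Proof of Theorem~\ref{Theo D}.} Assume there is such a graph. For the multiplicity $k$ of $\theta$ we have
\[k=\frac{st(s+1)(t+1)}{m}, \qquad \frac{mk}{n}=\frac{st(t+1)}{st+1}.\]
Put $d=\gcd(st+1,t+1)$. Then
\[a=\frac{st(t+1)}{d}, \qquad b=\frac{st+1}{d},\]
and $d$ divides $(s+1)(t+1)-(st+1)=m$.

\medskip
Suppose $m$ is odd. Then $m \equiv d \equiv 1 \pmod 4$. One of $s,t$ is congruent to $3$ modulo $4$, and so the other one is congruent to $2$.
It follows that $a$ is even, that $4$ divides $k$, and that $b \equiv st+1 \equiv 3 \pmod 4$.

\medskip
Suppose $m$ is even. Then $m \equiv 2 \pmod 8$, and hence $s$ and $t$ are congruent to $3$ and $7$ modulo $8$ in some order. Thus
$st+1 \equiv 6 \pmod 8$. The number $d$ is an even divisor of $m$, so $d \equiv 2 \pmod 8$ and $b \equiv 3 \pmod 4$. Since $4$ divides both
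$s+1$ and $t+1$, we again find that $a$ is even and that $4$ divides $k$.

\medskip
In both cases we have a contradiction to Theorem~\ref{Theo C}(i). $\;\:\square$

\bigskip
{\bf Infinitely many orders that do not occur.} Let $(s,t)=(2p,3p)$, where $p=5$ or $p$ is a prime congruent to $13$ or $17$ modulo $20$. Then $5$
divides $p(2p+1)(3p+1)$, so $s+t=5p$ divides $st(s+1)(t+1)$. Moreover, $s<t \le s^2-s$. The classical restrictions are therefore satisfied. On the
other hand, $t \equiv 3 \pmod 4$ and $5p$ is a sum of two coprime squares. By Theorem~\ref{Theo D}, {\em there is no generalized quadrangle of order
$(2p,3p)$.} $\;\:\square$

\end{document}
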